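\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\G{{\Gamma}}
\def\f{{\mathfrak f}}
\def\O{{\mathcal O}}
\def\W{{\mathcal W}}
\def\I{{\mathcal I}}
\def\CC{{\mathcal C}}
\def\LL{{\mathcal L}}
\def\ee{{\varepsilon}}
\def\hf{{\tfrac12}}
\def\an{{\mathrm{an}}}

\title{Non-vanishing of central values for powers of Hecke characters of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
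We prove that only boundedly many central $L$-values with root number $+1$ vanish on a line of self-dual Hecke characters of a CM field, provided the direction of the line is nondegenerate. This extends Greenberg's theorem on the odd powers of a Hecke character from imaginary quadratic fields to nondegenerate CM types of every degree. For a generic CM field of degree $2d$, only $O(H^\varepsilon)$ of the roughly $H^d$ central values with bounded conductor, root number $+1$ and infinity type of size at most $H$ can vanish. Similar results are obtained for twists of Hilbert modular forms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $K$ be a CM field of degree $2d$, with maximal totally real subfield $F$, and let $\eta$ be the quadratic character of $\A_F^\times$ attached to $K/F$. By a Hecke character we mean a unitary character of $\A_K^\times/K^\times$. It is \emph{self-dual} if its restriction to $\A_F^\times$ is $\eta$, and \emph{anticyclotomic} if this restriction is trivial. For self-dual $\lambda$, the functional equation of $L(s,\lambda)$ has centre $\hf$ and a sign $W(\lambda)=\pm1$. If the sign is $-1$ then $L(\hf,\lambda)=0$. We are concerned with the sign $+1$.

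Let $I$ be the set of embeddings of $K$ in $\overline\Q\subset\C$ and put
$$
V:=\{e:I\to\Q \mid e(\overline\tau)=-e(\tau)\text{ for all }\tau\in I\}.
$$
This space has dimension $d$, and $G:=\operatorname{Gal}(\overline\Q/\Q)$ acts on it by $(ge)(g\tau)=e(\tau)$. A self-dual or anticyclotomic character $\lambda$ has an \emph{infinity type} $e=e(\lambda)\in V$, determined by
$$
\lambda_\infty(x)=\prod_{\tau\in\Phi}\bigl(\tau x/|\tau x|\bigr)^{e(\tau)}
$$
for any CM type $\Phi\subset I$. The $e(\tau)$ are odd integers in the first case and even integers in the second. Write $\|\lambda\|:=\max_\tau|e(\tau)|$.

For a CM type $\Phi$, let $e_\Phi\in V$ be the function equal to $1$ on $\Phi$. Self-dual characters $\psi$ with $e(\psi)=e_\Phi$ come from abelian varieties with complex multiplication, and their odd powers are again self-dual. For $d=1$, Greenberg \cite{Gr83,Gr85} proved that
\begin{equation}\label{green}
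L(\hf,\psi^{2k-1})\neq0\quad\text{for all but finitely many $k\geqslant1$ with }W(\psi^{2k-1})=1.
\end{equation}
Rohrlich \cite{Ro} proved a companion result for anticyclotomic twists of finite order. Both proofs rest on an average of $L$-values. For general $d$, the family in \eqref{green} has $H$ members with $k\leqslant H$, while the analytic conductors are of size $H^{2d}$. It is therefore very thin.

Much is known over CM fields for other families. Analytic methods treat averages over class group characters with the infinity type fixed; see Masri and Yang \cite{MY} and L.~Yang \cite{Ya}. Hida \cite{Hi} and Hsieh \cite{Hs1} showed that the $d$-variable anticyclotomic $p$-adic $L$-function of Katz is non-zero when the sign is $+1$. With the Weierstrass preparation theorem, this bounds by $O(H^{d-1})$ the number of vanishing values with sign $+1$, bounded conductor and $\|\lambda\|\leqslant H$. It does not prevent a whole line of values from vanishing. Burungale and Hida \cite{BH} restricted this function to the direction of one prime $\mathfrak p$ of $F$. When $\mathfrak p$ has degree one, this handles lines on which a single coordinate of the infinity type varies. Burungale, He, Tian and Ye \cite{BHTY} proved the analogue of Rohrlich's theorem in the same directions. In \eqref{green} all the coordinates vary together. As far as we know, for $d>1$ and general $\psi$ it was not known even that infinitely many of these values are non-zero.

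\subsection{The main results}
Call a subset of $V$ \emph{nondegenerate} if it lies in no proper $G$-stable subspace. A CM type $\Phi$ is nondegenerate in the sense of Kubota \cite{Ku} exactly when $e_\Phi$ is. Throughout, $\f$ is a non-zero ideal of $\O_K$.

\begin{theorem}\label{lines}
There is a constant $N=N(K,\f)$ with the following property. Let $\lambda$ be self-dual and $\xi$ anticyclotomic, both with conductor dividing $\f$, and suppose that $e(\xi)$ is nondegenerate. Then at most $N$ integers $n$ satisfy
$$
W(\lambda\xi^n)=1\quad\text{and}\quad L(\hf,\lambda\xi^n)=0.
$$
\end{theorem}

Theorem \ref{lines} is proved in \S\ref{hecke}. It contains the extension of Greenberg's theorem:

\begin{theorem}\label{powers}
Let $\Phi$ be a nondegenerate CM type of any CM field, and let $\psi$ be self-dual with $e(\psi)=e_\Phi$. Then \eqref{green} holds.
\end{theorem}

\begin{remark}
Some hypothesis on $\Phi$ is needed: Example \ref{counter} gives an imprimitive type for which \eqref{green} is false. We do not know whether \eqref{green} holds for types that are primitive but degenerate. Our proof does not give an explicit value of $N$.
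\end{remark}

Next we let the infinity type vary freely. Denote by $\delta=\delta(K)$ the largest dimension of a proper $G$-stable subspace of $V$.

\begin{theorem}\label{count}
For every $\ee>0$, the number of self-dual $\lambda$ with conductor dividing $\f$ and
$$
\|\lambda\|\leqslant H,\qquad W(\lambda)=1,\qquad L(\hf,\lambda)=0
$$
is $O_{K,\f,\ee}(H^{\delta+\ee})$. In particular, it is $O_{K,\f,\ee}(H^\ee)$ when $G$ acts irreducibly on $V$.
\end{theorem}

If any character of conductor dividing $\f$ has sign $+1$, then the total number of those with $\|\lambda\|\leqslant H$ and sign $+1$ is of order $H^d$. We have $\delta=0$ for a generic CM field; see \S\ref{odd}. Theorem \ref{count} is proved in \S\ref{counting}, and in \S\ref{hilbert} we give versions of Theorems \ref{lines} and \ref{count} for Rankin--Selberg $L$-functions.

The idea of the proof is as follows. Katz's measure links large infinity types with twists of finite order, a link already used by Greenberg. If it vanishes at many points of a line, then it vanishes on a one-parameter group of finite order twists of each of these points. But there is one such measure for each embedding $\overline\Q\to\C_p$, and all of them interpolate the same complex numbers. Changing the embedding replaces the one-parameter group by a Galois conjugate, so we may repeat the step in a new direction. For a nondegenerate line these directions generate all twists, which contradicts the theorem of Hida and Hsieh. For Theorem \ref{count} we combine this with the strategy of Pila and Zannier \cite{PZ}, using the $p$-adic counting theorem of Cluckers, Comte and Loeser \cite{CCL}.

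\section{Applications}

\subsection{Non-vanishing for odd powers}\label{odd}

\begin{proof}[Proof of Theorem \ref{powers}]
The character $\xi=\psi^2$ is anticyclotomic with $e(\xi)=2e_\Phi$. Apply Theorem \ref{lines} with $\lambda=\psi$ and $n=k-1$.
\end{proof}

\begin{example}
If $d$ is prime then every primitive CM type is nondegenerate; see \cite{Yan}. So \eqref{green} holds for all primitive types of quartic and sextic CM fields, for instance. It also holds for $K=\Q(e^{2\pi i/l})$, with $l$ any odd prime, and the type indexed by $1,\dots,(l-1)/2$, which is nondegenerate by \cite{Ku}.
\end{example}

\begin{example}
Suppose that each transposition $\tau\leftrightarrow\overline\tau$ of $I$ is induced by an element of $G$, as for a generic CM field. A $G$-stable subspace of $V$ is then a sum of coordinate lines, and $G$ permutes these lines transitively. Hence $\delta=0$ and every non-zero direction is nondegenerate.

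We also have $\delta=0$ if $d$ is prime and $K$ has no imaginary quadratic subfield. Indeed, for odd $d$ some element of $G$ acts on $V$ with characteristic polynomial $x^d-1$. So for any prime $d$, if $V$ is reducible then it contains a stable line $\Q e$. The function $e$ is nowhere zero, by transitivity. The character of $G$ on $\Q e$ is therefore trivial on the stabilizer of any $\tau\in I$, and it cuts out an imaginary quadratic subfield of $\tau(K)$.
\end{example}

\subsection{Non-vanishing in $\Z_p$-extensions}
Let $\psi$ be as in Theorem \ref{powers}. Let $p$ be an odd prime that splits completely in $K$ and is prime to the conductor of $\psi$. An isomorphism $\iota:\C\to\C_p$ gives a $p$-adic avatar of $\psi^2$, whose logarithm cuts out an anticyclotomic $\Z_p$-extension $K_\infty/K$. In contrast to the $\Z_p$-extensions of \cite{BHTY}, this one is ramified at every prime above $p$.

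\begin{theorem}
If $W(\psi)=1$ then $L(\hf,\psi\chi)\neq0$ for all but finitely many finite order characters $\chi$ of $\operatorname{Gal}(K_\infty/K)$.
\end{theorem}

\begin{proof}
We use the notation of \S\S\ref{anti}--\ref{hecke}, with $\f$ the conductor of $\psi$ and $\iota\in\I$. Put $\xi=\psi^{2n_0}$ and $\ell=\ell_\iota(\xi)$. The characters in question are the $\zeta^\ell$ with $\zeta\in\mu_{p^\infty}$. Let $\mu_\iota$ be the measure of Proposition \ref{interp} for $\lambda=\psi$, and put $g(z)=\int z^\ell\,d\mu_\iota\in\W[[z-1]]$. By Lemma \ref{root} and Theorem \ref{lines}, $g(\exp(pn))\neq0$ for all large integers $n$. So $g$ has finitely many zeros, by Weierstrass preparation. Finally, $L(\hf,\psi\zeta^\ell)=0$ if and only if $g(\iota\zeta)=0$.
\end{proof}

\section{Anticyclotomic characters}\label{anti}

Fix an odd prime $p$ that splits completely in $K$ and is prime to $\f$. Put $U=(\O_K\otimes\Z_p)^\times$. Let $\G\cong\Z_p^d$ be the Galois group of the maximal anticyclotomic $\Z_p^d$-extension of $K$. By class field theory, $\G$ is the largest torsion-free pro-$p$ quotient of the compact group $\A_K^\times/K^\times\A_F^\times$. The map $U\to\G$ has open image, and its kernel consists of the $x$ for which $x/\overline x$ has finite order. Write
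$$
\G^*:=\operatorname{Hom}(\G,\Z_p),\qquad \widehat\G:=\operatorname{Hom}(\G,\mu_{p^\infty})=\G^*\otimes\mu_{p^\infty},
$$
with continuous homomorphisms and $\mu_{p^\infty}\subset\C^\times$. We regard the elements of $\widehat\G$ as anticyclotomic Hecke characters.

Let $\iota:\C\to\C_p$ be a field isomorphism. The maps $\iota\tau$, for $\tau\in I$, extend to the $2d$ coordinate projections of $K\otimes\Q_p\cong\Q_p^{2d}$. The \emph{$p$-adic avatar} of an anticyclotomic character $\xi$ of infinity type $e$ is
\begin{equation}\label{avatar}
\xi^\iota(x):=\iota\Bigl(\frac{\xi(x)}{\xi_\infty(x_\infty)}\Bigr)\prod_{\tau\in I}\iota\tau(x_p)^{e(\tau)/2}.
\end{equation}
It is a continuous $\C_p^\times$-valued character of $\A_K^\times/K^\times\A_F^\times$. For $\chi\in\widehat\G$ we have $\chi^\iota=\iota\circ\chi$.

\begin{lemma}\label{exist}
For each $\iota$, and each $e\in V$ with even integer values, there is an anticyclotomic character $\phi$ with $e(\phi)=e$ such that $\phi^\iota$ factors through $\G$ and takes values in a finite extension of $\Q_p$.
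\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ be the projection $\Z_p^\times\to1+p\Z_p$, and put $\rho(x)=\prod_\tau\langle\iota\tau(x)\rangle^{e(\tau)/2}$ for $x\in U$. Since $\rho(x)^2=\rho(x/\overline x)$, the character $\rho$ kills the kernel of $U\to\G$. It therefore defines a character of an open subgroup of $\G$, which we extend to $\G$. Now solve \eqref{avatar} for $\phi$, with $\phi^\iota=\rho$ and $\phi_\infty$ of type $e$. The result is continuous because $\rho(x)\prod_\tau\iota\tau(x_p)^{-e(\tau)/2}$ is locally constant. It is trivial on $K^\times\A_F^\times$, and hence unitary.
\end{proof}

Let $X_\f$ be the group of anticyclotomic characters with conductor dividing $\f$. Let $h$ be the order of the ray class group modulo $\f$, and put
$$
n_0:=h(p-1),\qquad X:=\{\xi^{n_0}\mid\xi\in X_\f\}.
$$
The kernel of $e:X_\f\to V$ has order dividing $h$. The image is a full lattice, since each character in Lemma \ref{exist} has an everywhere unramified power. So $X$ has finite index in $X_\f$, it is free of rank $d$, and $e$ embeds it in $V$.

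For $\xi\in X_\f$ we have $\xi^\iota(U)\subset\Z_p^\times$, and so all values of $(\xi^\iota)^h$ lie in $\Z_p^\times$. Thus for $\xi\in X$ the avatar $\xi^\iota$ takes values in $1+p\Z_p$ and factors through $\G$. We obtain homomorphisms
$$
\ell_\iota:X\to\G^*,\qquad \ell_\iota(\xi):=p^{-1}\log\xi^\iota .
$$
Fix a finite set $\I$ of isomorphisms $\iota$ whose restrictions to the Galois closure $\widetilde K\subset\C$ of $K$ give all the embeddings $\widetilde K\to\Q_p$.

\begin{lemma}\label{generate}
Let $\xi_1,\dots,\xi_r\in X$, and suppose that $\{e(\xi_1),\dots,e(\xi_r)\}$ is nondegenerate. Then $\widehat\G$ is generated by the characters
$$
\zeta^{\ell_\iota(\xi_i)}\qquad(\zeta\in\mu_{p^\infty},\ \iota\in\I,\ 1\leqslant i\leqslant r).
$$
\end{lemma}

\begin{proof}
Fix $\iota_0\in\I$ and define $\Theta:V\otimes\Q_p\to\operatorname{Hom}(U,\Q_p)$ by
$$
\Theta(e)(x):=\frac1{2p}\sum_{\tau\in I}e(\tau)\log\iota_0\tau(x).
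$$
This map is injective, because the $\iota_0\tau$ are the coordinates on $U$. If $\iota=\iota_0g$ on $\widetilde K$, with $g\in G$, then \eqref{avatar} shows that $\ell_\iota(\xi)$ restricts to $\Theta(g\,e(\xi))$ on $U$. The vectors $g\,e(\xi_i)$ span $V$. Hence the $\ell_\iota(\xi_i)$ generate a $\Z_p$-submodule of $\G^*$ of rank $d$, which has finite index. Tensoring its inclusion with the divisible group $\mu_{p^\infty}$ gives a surjection onto $\widehat\G$.
\end{proof}

We also need the following standard fact about root numbers.

\begin{lemma}\label{root}
Let $\lambda$ be self-dual, and let $\phi$ be anticyclotomic with $\phi^\iota$ factoring through $\G$. If $e(\lambda)$ and $e(\lambda\phi)$ are positive on the same CM type, then $W(\lambda\phi)=W(\lambda)$.
\end{lemma}

\begin{proof}
Write $W$ as the product of the local constants at $\hf$, as in \cite{Ta}. Use the standard additive character of $\A_F$ composed with $x\mapsto\operatorname{Tr}_{K/F}(\vartheta x)$, where $\overline\vartheta=-\vartheta\neq0$. Let $v$ be a place of $F$.

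If $v$ splits, then at the two places above $v$ the multiplicative characters are mutually inverse, and so are the additive ones. The two constants have product $1$. If $v$ is finite and does not split, then $v\nmid p$, and the compact group $K_v^\times/F_v^\times$ has trivial image in $\G$. So $\phi_v=1$. If $v$ is infinite and corresponds to $\tau$ with $e(\tau)>0$, then the constant is $(\pm i\,\tau\vartheta/|\tau\vartheta|)^{e(\tau)}$, with a fixed sign. This is an odd power of a fixed number $\pm1$, so it does not depend on $e(\tau)$.
\end{proof}

\section{Zeros on lines and grids}\label{grids}

From now on, $\W\subset\C_p$ denotes the ring of integers in a sufficiently large finite extension of the completed maximal unramified extension of $\Q_p$. It is a complete discrete valuation ring. Let
$$
B:=\{t\in\C_p^d\mid |t_i-1|<1\text{ for all }i\},
$$
and write $t^x=\prod_i t_i^{x_i}$ for $x\in\Z_p^d$. Our first step is a uniform version of Skolem's $p$-adic method.

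\begin{lemma}\label{uniform}
Let $\mu$ be a $\W$-valued measure on $\G$. There is an $N$ with the following property. For every continuous character $\rho:\G\to\C_p^\times$ and every $\ell\in\G^*$, the function
$$
g(z):=\int_\G\rho\,z^{\ell}\,d\mu\qquad(|z-1|<1)
$$
either vanishes identically, or satisfies $g(\exp(pn))=0$ for at most $N$ values of $n\in\Z_p$.
\end{lemma}

\begin{proof}
Identify $\G$ with $\Z_p^d$. Then $\rho(x)=t^x$ for some $t\in B$, and $\ell(x)=\sum_i v_ix_i$ for some $v\in\Z_p^d$. Regard $t$ and $v$ as variables for the moment. In the Noetherian ring
$$
R:=\W[[t_1-1,\dots,t_d-1]][v_1,\dots,v_d]
$$
define a sequence by the recursion
$$
f_0=\int t^x\,d\mu(x),\qquad f_{j+1}=\sum_{i=1}^d v_it_i\frac{\partial f_j}{\partial t_i}.
$$
Then $f_j(t,v)=\int\ell(x)^jt^x\,d\mu(x)$, and so
\begin{equation}\label{taylor}
g(\exp(pn))=\sum_{j\geqslant0}\frac{p^jf_j(t,v)}{j!}\,n^j\qquad(n\in\Z_p).
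\end{equation}
Choose $J$ such that all the $f_j$ lie in the ideal $(f_0,\dots,f_J)$.

Now fix $t$ and $v$, and put $c=\max_{j\leqslant J}|f_j(t,v)|$. Every element of $R$ has absolute value at most $1$ at $(t,v)$, so $|f_j(t,v)|\leqslant c$ for all $j$. If $c=0$ then the analytic function $g$ vanishes on $1+p\Z_p$, and hence identically. Suppose that $c>0$. Some coefficient in \eqref{taylor} has absolute value at least $|p|^Jc$. Since $p$ is odd, $|p^j/j!|\leqslant|p|^{j/2}$, so all coefficients with $j>2J$ are strictly smaller than this. By Strassman's theorem, \eqref{taylor} has at most $2J$ zeros.
\end{proof}

The next definition isolates the properties of $L$-values that we use.

\begin{definition}\label{def}
Let $\CC$ be the set of $\xi\in X$ for which $e(\xi)$ lies in a given convex subset of $V$. A function $\LL:\CC\times\widehat\G\to\C$ is \emph{interpolated} if there are $\W$-valued measures $\mu_\iota$ on $\G$, for $\iota\in\I$, which are not all zero and satisfy
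\begin{equation}\label{iff}
\int_\G(\xi\chi)^\iota\,d\mu_\iota=0\iff\LL(\xi,\chi)=0\qquad(\iota\in\I,\ \xi\in\CC,\ \chi\in\widehat\G).
\end{equation}
\end{definition}

By a \emph{grid of width $N$} with directions $\xi_1,\dots,\xi_r\in X$ we mean a set
$$
\mathcal G=\{\xi_0\xi_1^{n_1}\cdots\xi_r^{n_r}\mid n_1\in A_1,\dots,n_r\in A_r\},
$$
where $\xi_0\in X$ and each $A_i\subset\Z$ has $N+1$ elements. The grid is nondegenerate if $\{e(\xi_1),\dots,e(\xi_r)\}$ is. The following proposition is the heart of the paper.

\begin{prop}\label{grid}
Let $\LL$ be interpolated. There is an $N\geqslant1$ such that every nondegenerate grid $\mathcal G\subset\CC$ of width $N$ contains a character $\xi$ with $\LL(\xi,1)\neq0$.
\end{prop}

\begin{proof}
Take $N\geqslant1$ so that Lemma \ref{uniform} holds for each of the finitely many measures $\mu_\iota$. Suppose that $\LL(\xi,1)=0$ for all $\xi\in\mathcal G$. Then the set
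$$
S:=\{\chi\in\widehat\G\mid\LL(\xi,\chi)=0\text{ for all }\xi\in\mathcal G\}
$$
contains $1$. Let $\chi\in S$, $\iota\in\I$ and $1\leqslant i\leqslant r$. For $\xi=\xi_0\xi_1^{n_1}\cdots\xi_r^{n_r}\in\mathcal G$, consider
$$
g(z)=\int_\G(\xi\chi)^\iota\,z^{\ell_\iota(\xi_i)}\,d\mu_\iota .
$$
For $n\in\Z$ we have $g(\exp(pn))=\int(\xi\xi_i^n\chi)^\iota\,d\mu_\iota$. By \eqref{iff} this is zero for the $N+1$ integers $n\in A_i-n_i$. So $g$ vanishes identically, by Lemma \ref{uniform}. Put $z=\iota\zeta$ with $\zeta\in\mu_{p^\infty}$ and apply \eqref{iff} again. This gives
$$
\LL\bigl(\xi,\chi\,\zeta^{\ell_\iota(\xi_i)}\bigr)=0 .
$$
Since $\xi\in\mathcal G$ was arbitrary, $S$ is stable under multiplication by $\zeta^{\ell_\iota(\xi_i)}$.

The definition of $S$ does not involve $\iota$. Hence $S$ is stable under all the characters in Lemma \ref{generate}, and $S=\widehat\G$. Fix $\xi\in\mathcal G$. For each $\iota\in\I$, the measure $\xi^\iota\mu_\iota$ now annihilates every character of finite order. It therefore annihilates every locally constant function and is zero. So all the $\mu_\iota$ are zero, contrary to Definition \ref{def}.
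\end{proof}

\section{Central values of Hecke $L$-functions}\label{hecke}

\subsection{The $p$-adic $L$-functions}
We need the following result. The measure is due to Katz \cite{Ka} and Hida and Tilouine \cite{HT}. Its non-vanishing is due to Hida \cite{Hi}, for conductors supported at split primes, and to Hsieh \cite{Hs1} in general.

\begin{theorem}\label{katz}
Let $\Sigma$ be a CM type, let $\iota:\C\to\C_p$ be an isomorphism, and let $\lambda_0$ be self-dual with $e(\lambda_0)=e_\Sigma$. There is a $\W$-valued measure $\nu$ on $\G$ with the following property. For every anticyclotomic $\phi$ such that $\phi^\iota$ factors through $\G$ and $e(\phi)\geqslant0$ on $\Sigma$,
$$
\int_\G\phi^\iota\,d\nu=C(\phi)\,\iota\bigl(L(\hf,\lambda_0\phi)\bigr)\qquad\text{with }C(\phi)\in\C_p^\times .
$$
If $W(\lambda_0)=1$ then $\nu\neq0$.
\end{theorem}

This is the interpolation formula in the introduction of \cite{Hs1}, together with Theorem A there, for the branch character $\lambda_0|\cdot|_{\A_K}^{1/2}$. The hypotheses are that $p$ is odd and unramified in $F$, and that $\Sigma$ is $p$-ordinary for $\iota$. As $p$ splits completely, they hold for \emph{every} pair $(\Sigma,\iota)$. The factor $C(\phi)$ is made up of periods, Gamma values, non-zero constants, and local $L$- and $\epsilon$-factors of unitary characters at $\hf$. So it is finite and non-zero. Theorem A of \cite{Hs1} gives a finite value for the $\mu$-invariant of $\nu$ when $W(\lambda_0)=1$.

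That the values of $\nu$ lie in a ring $\W$ is part of the construction. One evaluates a measure with values in $p$-adic Hilbert modular forms, defined over a finite extension of $\Z_p$, at finitely many ordinary CM points with trivialized formal group. These points are defined over such a ring.

\begin{prop}\label{interp}
Let $\lambda$ be self-dual with $W(\lambda)=1$, and let $\Sigma$ be the CM type on which $e(\lambda)$ is positive. Put
$$
\CC_\lambda:=\{\xi\in X\mid e(\lambda\xi)>0\text{ on }\Sigma\}.
$$
Then $\LL(\xi,\chi):=L(\hf,\lambda\xi\chi)$ is interpolated on $\CC_\lambda\times\widehat\G$.
\end{prop}

\begin{proof}
Let $\iota\in\I$. Lemma \ref{exist} gives a character $\phi$ with $e(\phi)=e(\lambda)-e_\Sigma$ and with $\phi^\iota$ factoring through $\G$. The character $\lambda_0=\lambda\phi^{-1}$ has infinity type $e_\Sigma$, and $W(\lambda_0)=1$ by Lemma \ref{root}. Let $\nu$ be the measure of Theorem \ref{katz} and put $\mu_\iota=\phi^\iota\nu$, which is non-zero. For $\xi\in\CC_\lambda$ and $\chi\in\widehat\G$ we have $e(\phi\xi\chi)=e(\lambda\xi)-e_\Sigma\geqslant0$ on $\Sigma$. Since $\lambda_0\phi\xi\chi=\lambda\xi\chi$, Theorem \ref{katz} gives \eqref{iff}.
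\end{proof}

The self-dual characters with conductor dividing $\f$ form finitely many cosets of $X$. Divide each coset according to the CM type on which the infinity type is positive, and call the resulting finitely many sets \emph{cells}. The cell containing $\lambda$ is $\lambda\CC_\lambda$. By Lemma \ref{root}, the root number is constant on each cell. Each cell has on the order of $H^d$ members with $\|\lambda\|\leqslant H$, for large $H$.

\begin{proof}[Proof of Theorem \ref{lines}]
Choose a base point in each cell with root number $+1$, and apply Propositions \ref{interp} and \ref{grid}. Let $N_1$ be the largest of the resulting constants. It depends only on $K$, $\f$ and our fixed choices.

Given $\lambda$ and $\xi$, divide the integers $n$ into classes according to $n\bmod n_0$ and the CM type on which $e(\lambda\xi^n)$ is positive. There are at most $2^dn_0$ classes. For $n$ in one class, the characters $\lambda\xi^n$ lie in a single cell. After division by the base point, any $N_1+1$ of them form a grid with the single nondegenerate direction $\xi^{n_0}\in X$. If the root number of the cell is $+1$, it follows that at most $N_1$ of their central values vanish. So we may take $N=2^dn_0N_1$.
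\end{proof}

\subsection{An example}
Base change can force central values to vanish in a degenerate direction.

\begin{example}\label{counter}
Let $\psi_5$ and $\psi_{13}$ be the self-dual characters of $\Q(i)$ attached to the curves $y^2=x^3-n^2x$ with $n=5$ and $n=13$. Both have root number $-1$, since $n\equiv5\bmod8$. The curves are quadratic twists of each other by $65$. Let $K=\Q(i,\sqrt{65})$ and let $\psi$ be $\psi_5$ composed with the norm from $K$ to $\Q(i)$. Then $\psi$ is self-dual, its infinity type is $e_\Phi$ with $\Phi$ imprimitive, and
$$
L(s,\psi^{2k-1})=L(s,\psi_5^{2k-1})\,L(s,\psi_{13}^{2k-1}).
$$
By Lemma \ref{root} for $\Q(i)$, both factors have root number $-1$ for all positive $k$ in some progression $k\equiv1\bmod n_0$. For these $k$ we have $W(\psi^{2k-1})=1$ and $L(\hf,\psi^{2k-1})=0$. Thus \eqref{green} fails. Here $\delta=1$, so the exponent $\delta$ in Theorem \ref{count} cannot be lowered for this field.
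\end{example}

\section{Counting the vanishing values}\label{counting}

\subsection{Algebraic subvarieties of the zero set}
For $f\in\W[[t_1-1,\dots,t_d-1]]$ put
$$
Z_f:=\{s\in\Z_p^d\mid f(\exp(ps))=0\},
$$
where $\exp$ is applied to each coordinate. We first prove a statement of Ax--Lindemann type. It is related to the rigidity theorems for formal tori of Monsky \cite{Mo} and Serban \cite{Se}, which Pollack and Serban \cite{PS} applied to $L$-values in Hida families. For Ax--Lindemann theorems in other $p$-adic settings see \cite{CL,HK}.

\begin{prop}\label{ax}
Let $Y$ be a smooth irreducible locally closed subvariety of affine $d$-space over $\C_p$, and let $y\in Y\cap\Z_p^d$. Suppose that $f(\exp(ps))=0$ for all $s$ in a neighbourhood of $y$ in the rigid space $Y^\an$. Then there is an affine subspace $A$ of $\Q_p^d$ such that $Y\subset A_{\C_p}$ and $A\cap\Z_p^d\subset Z_f$.
\end{prop}

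\begin{proof}
View $B$ as a rigid space, and let $\Lambda=p^{-1}\log$ be the map from $B$ to affine $d$-space. It is invariant under the torsion subgroup $T$ of $B$, which is transitive on its fibres. On the polydisc $|s_i|\leqslant|p|^{-n}$, the equation $\Lambda(t)=s$ says that
$$
t^{p^n}=\zeta\exp(p^{n+1}s)\quad\text{for some }\zeta\in T.
$$
So over this polydisc $\Lambda$ is a disjoint union of finite \'etale Kummer coverings. Hence, for any connected affinoid open $D\subset Y^\an$, each connected component of $\Lambda^{-1}(D)$ is a finite \'etale Galois covering of $D$. Its Galois group is its stabilizer in $T$.

Let $Y_0$ be the connected component of $\Lambda^{-1}(Y^\an)$ through $t_0=\exp(py)$, and let $\Delta\subset T$ be its stabilizer. The space $Y_0$ is smooth and connected, and $f$ vanishes on it near $t_0$. By the identity theorem, $f$ vanishes on all of $Y_0$. Since $Y^\an$ is connected, the local description shows that $Y_0$ maps onto $Y^\an$. The fibres are the orbits of $\Delta$, because an element of $T$ carrying one point of $Y_0$ to another preserves $Y_0$. The local description also shows that a $\Delta$-invariant analytic function on $Y_0$ descends to $Y^\an$.

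Put
$$
M:=\{x\in\Z_p^d\mid\zeta^x=1\text{ for all }\zeta\in\Delta\}.
$$
For $x\in M$ the function $t^x$ is $\Delta$-invariant, and so it descends to a bounded analytic function on $Y^\an$. Such a function is constant. To see this, join two points of $Y$ by an irreducible curve and pass to its normalization. A bounded analytic function extends across the punctures, and an analytic function on a complete connected curve is constant. Taking logarithms, we find that $\sum_i x_is_i$ is constant on $Y$ for each $x\in M$. Thus $Y\subset A_{\C_p}$, where $A=y+M^\perp$ and $M^\perp\subset\Q_p^d$ is the orthogonal complement.

Finally let $w\in M^\perp\cap\Z_p^d$. For every $p$-power root of unity $\zeta\in\C_p$, the point $\zeta^w=(\zeta^{w_1},\dots,\zeta^{w_d})$ of $T$ is annihilated by $M$. By Pontryagin duality it lies in $\Delta$, and therefore $f(t_0\zeta^w)=0$. The series $f(t_0z^w)\in\W[[z-1]]$ thus has infinitely many zeros, and is zero by Weierstrass preparation. Putting $z=\exp(p)$ gives $y+w\in Z_f$.
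\end{proof}

\subsection{Integer points}
We use the $p$-adic Pila--Wilkie theorem \cite[Theorem 4.2.3]{CCL}, in the form given in \cite[Theorem 4.7]{CL}. It implies the following. Let $Z\subset\Q_p^d$ be subanalytic and let $\ee>0$. There is a semialgebraic family $(S_u)$ of subsets of $\Q_p^d$ such that, for $H\geqslant2$, the points of $Z\cap\Z^d\cap[-H,H]^d$ are covered by $O(H^\ee)$ subsets of $Z$, called blocks. Each block is either a point, or a $\Q_p$-analytic manifold of pure dimension $r>0$ contained in some $S_u$ of dimension $r$.

\begin{prop}\label{cover}
For $\ee>0$ and $H\geqslant2$, the set $Z_f\cap\Z^d\cap[-H,H]^d$ is covered by $O_{f,\ee}(H^\ee)$ affine subspaces $A\subset\Q_p^d$ with $A\cap\Z_p^d\subset Z_f$. Points count as affine subspaces here.
\end{prop}

\begin{proof}
Expand the coefficients of $f$ in a topological $\Z_p$-basis of $\W$. This gives series $f_b\in\Z_p[[t_1-1,\dots,t_d-1]]$ with $Z_f=\bigcap_bZ_{f_b}$. Finitely many of the $f_b$ suffice, as this ring is Noetherian. Each $f_b(\exp(ps))$ is a convergent power series on $\Z_p^d$, so $Z_f$ is subanalytic. It remains to cover each block of dimension $r>0$ by a bounded number of subspaces $A$.

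Let the block lie in $S_u$, of dimension $r$. The projection of $S_u$ to any $r+1$ of the coordinates has empty interior. By Macintyre's quantifier elimination \cite{Ma}, this projection is a Boolean combination of conditions saying that $P(s,u)$ is an $n$-th power, where the pairs $(P,n)$ come from a fixed finite list. These conditions are locally constant in $s$ away from the zeros of those $P(\cdot,u)$ that are not identically zero. Hence a non-zero polynomial of bounded degree vanishes on the projection. Taking all choices of $r+1$ coordinates, we see that $S_u$ lies in an algebraic set $Y_u$ of dimension at most $r$. By B\'ezout's theorem, $Y_u$ has a bounded number of irreducible components over $\C_p$.

Let $m$ be a point of the block. Parametrize a neighbourhood of $m$ in the block by an immersion $\alpha$ of $\Z_p^r$, given by convergent power series. These series lie in an integral domain, so the Zariski closure $Y'$ of the image of $\alpha$ over $\C_p$ is irreducible. It has dimension at least $r$, and is therefore a component of $Y_u$. The image of $\alpha$ contains a smooth point $y$ of $Y'$, and near this point $\alpha$ is a local isomorphism onto $(Y')^\an$. The power series $f(\exp(p\alpha))$ is zero. So Proposition \ref{ax} applies to the smooth locus of $Y'$, and gives a subspace $A$ with $m\in Y'\subset A_{\C_p}$. We need only one such subspace for each component of $Y_u$.
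\end{proof}

\begin{prop}\label{few}
If $\LL$ is interpolated, then the number of $\xi\in\CC$ with $\|\xi\|\leqslant H$ and $\LL(\xi,1)=0$ is $O(H^{\delta+\ee})$ for every $\ee>0$.
\end{prop}

\begin{proof}
Choose a basis $\xi_1,\dots,\xi_d$ of $X$, and use it to identify $X$ with $\Z^d$ and $V$ with $\Q^d$. Fix $\iota\in\I$ and put
$$
f(t):=\int_\G\prod_{i=1}^d t_i^{\ell_\iota(\xi_i)}\,d\mu_\iota .
$$
By \eqref{iff}, a point $m\in\CC$ has $\LL(m,1)=0$ if and only if $m\in Z_f$. In view of Proposition \ref{cover}, it is enough to show that $A\cap\CC$ has $O(H^\delta)$ points in $[-H,H]^d$, uniformly for all affine subspaces $A$ with $A\cap\Z_p^d\subset Z_f$.

Let $N$ be as in Proposition \ref{grid}. Let $P$ be the set of points of $A\cap\CC$ in one residue class modulo $dN$, and suppose it has more than one element. Choose affinely independent points $m_0,\dots,m_r\in P$ with the same affine span as $P$, and put
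$$
v_i:=\frac{m_i-m_0}{dN}\in\Z^d\qquad(1\leqslant i\leqslant r).
$$
Since $r\leqslant d$, the grid
$$
\{m_0+n_1v_1+\dots+n_rv_r\mid0\leqslant n_i\leqslant N\}
$$
lies in the convex hull of $m_0,\dots,m_r$. It is therefore contained in $A\cap\CC$, and $\LL(\cdot,1)$ vanishes on it. By Proposition \ref{grid}, the $v_i$ lie in a proper $G$-stable subspace of $V$, so $r\leqslant\delta$. Hence $P$ has at most $(2H+1)^\delta$ points in $[-H,H]^d$. There are $(dN)^d$ residue classes, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Apply Propositions \ref{interp} and \ref{few} to each of the finitely many cells with root number $+1$.
\end{proof}

\section{Analogues for Hilbert modular forms}\label{hilbert}

Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_2(\A_F)$ with trivial central character. Assume that $\pi$ is a discrete series of weight $k_\tau\geqslant2$ at the real place below each $\tau\in I$, that $\pi$ does not have complex multiplication, and that every prime dividing its conductor splits in $K$. For an anticyclotomic character $\alpha$, let $L(s,\pi\times\alpha)$ be the $L$-function of the base change of $\pi$ to $K$, twisted by $\alpha$. Call $\alpha$ \emph{large} if $|e(\alpha)(\tau)|\geqslant k_\tau$ for all $\tau$.

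\begin{theorem}
Let $\pi$ be as above, and consider anticyclotomic characters with conductor dividing $\f$.
\begin{enumerate}
\item There is an $N=N(K,\pi,\f)$ such that, for all such $\alpha$ and $\xi$ with $e(\xi)$ nondegenerate, there are at most $N$ integers $n$ for which $\alpha\xi^n$ is large and $L(\hf,\pi\times\alpha\xi^n)=0$.
\item The number of large $\alpha$ with $\|\alpha\|\leqslant H$ and $L(\hf,\pi\times\alpha)=0$ is $O_{K,\pi,\f,\ee}(H^{\delta+\ee})$ for every $\ee>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Dimitrov \cite[\S3]{Di}, for all but finitely many $p$ the residual $p$-adic Galois representations of $\pi$ have image containing a conjugate of $\mathrm{SL}_2(\mathbb F_p)$. For $p\geqslant5$ they are then absolutely irreducible on $\operatorname{Gal}(\overline\Q/K)$. Choose such a $p$ in \S\ref{anti}, prime to the conductor of $\pi$ and to the order of $(\O_K/\f)^\times$.

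Let $\Sigma$ be a CM type, and let $\alpha_0$ be anticyclotomic with $e(\alpha_0)(\tau)=k_\tau$ for $\tau\in\Sigma$. For each $\iota$, Theorem A of Hsieh \cite{Hs2} gives a measure $\nu$ on $\G$ with
$$
\Bigl(\int_\G\phi^\iota\,d\nu\Bigr)^2=C(\phi)\,\iota\bigl(L(\hf,\pi\times\alpha_0\phi)\bigr),\qquad C(\phi)\in\C_p^\times,
$$
for the same characters $\phi$ as in Theorem \ref{katz}. Its hypotheses on the non-split primes dividing the conductor of $\pi$ are empty here. The factor $C(\phi)$ is non-zero because the local $L$-factors of unitary twists of $\pi$ are finite at $\hf$. This measure also arises by evaluation at finitely many ordinary CM points, and up to a non-zero scalar it is $\W$-valued. Theorem B of \cite{Hs2} shows that $\nu\neq0$ under three conditions: $p$ is unramified in $F$; the residual representation is absolutely irreducible over $K$; and $p$ does not divide the order of $\alpha_0(\O_{K_v}^\times)$ for any non-split $v$.

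Now let $\alpha\in X_\f$ be large, with $e(\alpha)$ positive on $\Sigma$, and put
$$
\CC=\{\xi\in X\mid e(\alpha\xi)(\tau)\geqslant k_\tau\text{ for all }\tau\in\Sigma\}.
$$
The weights $k_\tau$ are even. So for each $\iota\in\I$, Lemma \ref{exist} lets us write $\alpha=\alpha_0\phi$ with $\alpha_0$ as above and $\phi^\iota$ factoring through $\G$. The three conditions hold by our choice of $p$, since $\phi$ is unramified outside $p$. The measures $\mu_\iota=\phi^\iota\nu$ show that $L(\hf,\pi\times\alpha\xi\chi)$ is interpolated on $\CC\times\widehat\G$.

The large characters in $X_\f$ form finitely many sets $\alpha\CC$. Part (i) now follows from Proposition \ref{grid}, exactly as in the proof of Theorem \ref{lines}, and part (ii) follows from Proposition \ref{few}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHTY} A. Burungale, W. He, Y. Tian and X. Ye, Mod $\ell$ non-vanishing of self-dual Hecke $L$-values over CM fields and applications, arXiv:2508.19706.

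\bibitem{BH} A. Burungale and H. Hida, $\mathfrak p$-rigidity and Iwasawa $\mu$-invariants, \emph{Algebra Number Theory} 11 (2017), 1921--1951.

\bibitem{CL} A. Chambert-Loir and F. Loeser, A nonarchimedean Ax--Lindemann theorem, \emph{Algebra Number Theory} 11 (2017), 1967--1999.

\bibitem{CCL} R. Cluckers, G. Comte and F. Loeser, Non-archimedean Yomdin--Gromov parametrizations and points of bounded height, \emph{Forum Math. Pi} 3 (2015), e5.

\bibitem{Di} M. Dimitrov, Galois representations modulo $p$ and cohomology of Hilbert modular varieties, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005), 505--551.

\bibitem{Gr83} R. Greenberg, On the Birch and Swinnerton-Dyer conjecture, \emph{Invent. Math.} 72 (1983), 241--265.

\bibitem{Gr85} R. Greenberg, On the critical values of Hecke $L$-functions for imaginary quadratic fields, \emph{Invent. Math.} 79 (1985), 79--94.

\bibitem{Hi} H. Hida, The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions, \emph{Ann. of Math.} 172 (2010), 41--137.

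\bibitem{HT} H. Hida and J. Tilouine, Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993), 189--259.

\bibitem{HK} S. Howe and C. Klevdal, Admissible pairs and $p$-adic Hodge structures II: The bi-analytic Ax--Lindemann theorem, arXiv:2308.11064.

\bibitem{Hs1} M.-L. Hsieh, On the $\mu$-invariant of anticyclotomic $p$-adic $L$-functions for CM fields, \emph{J. Reine Angew. Math.} 688 (2014), 67--100.

\bibitem{Hs2} M.-L. Hsieh, Special values of anticyclotomic Rankin--Selberg $L$-functions, \emph{Doc. Math.} 19 (2014), 709--767.

\bibitem{Ka} N. M. Katz, $p$-adic $L$-functions for CM fields, \emph{Invent. Math.} 49 (1978), 199--297.

\bibitem{Ku} T. Kubota, On the field extension by complex multiplication, \emph{Trans. Amer. Math. Soc.} 118 (1965), 113--122.

\bibitem{Ma} A. Macintyre, On definable subsets of $p$-adic fields, \emph{J. Symbolic Logic} 41 (1976), 605--610.

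\bibitem{MY} R. Masri and T. Yang, Nonvanishing of Hecke $L$-functions for CM fields and ranks of abelian varieties, \emph{Geom. Funct. Anal.} 21 (2011), 648--679.

\bibitem{Mo} P. Monsky, On $p$-adic power series, \emph{Math. Ann.} 255 (1981), 217--227.

\bibitem{PZ} J. Pila and U. Zannier, Rational points in periodic analytic sets and the Manin--Mumford conjecture, \emph{Rend. Lincei Mat. Appl.} 19 (2008), 149--162.

\bibitem{PS} R. Pollack and V. Serban, Non-vanishing of critical $L$-values in Hida families, arXiv:2208.02769.

\bibitem{Ro} D. E. Rohrlich, On $L$-functions of elliptic curves and anticyclotomic towers, \emph{Invent. Math.} 75 (1984), 383--408.

\bibitem{Se} V. Serban, An infinitesimal $p$-adic multiplicative Manin--Mumford conjecture, \emph{J. Th\'eor. Nombres Bordeaux} 30 (2018), 393--408.

\bibitem{Ta} J. Tate, Number theoretic background, \emph{Proc. Sympos. Pure Math.} 33, Part 2, Amer. Math. Soc., 1979, 3--26.

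\bibitem{Yan} H. Yanai, On the rank of CM-type, \emph{Nagoya Math. J.} 97 (1985), 169--172.

\bibitem{Ya} L. Yang, Fourier spectral reciprocity and canonical Hecke $L$-functions, arXiv:2608.23886.

\end{thebibliography}

\end{document}
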